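\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark}{Remark}

\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\id}{\mathrm{id}}

\title[Minimality and Growth in Homology]
{Minimal diffeomorphisms with exponential growth in homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

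\begin{document}

\begin{abstract}
We show that a minimal diffeomorphism can act on the first homology group with an eigenvalue of modulus greater than one, so that every map homotopic to it has positive topological entropy. Volume-preserving examples of class $C^r$ exist on $\TT^9$ for every finite $r$. The eigenvalues that can occur are exactly the algebraic integers with a conjugate on the unit circle. We also determine all homotopy classes of tori that contain a strictly ergodic homeomorphism.
\end{abstract}

\maketitle

\section{Introduction}

An old problem asks what positive topological entropy implies about the invariant sets and the invariant measures of a system. Its extreme form, which goes back to Parry, is whether a minimal or strictly ergodic system can have positive entropy. A $C^{1+\al}$ surface diffeomorphism cannot, by the horseshoe theorem of Katok \cite{Ka80}. In other settings there are examples. Positive entropy occurs for strictly ergodic subshifts \cite{HK}, for a minimal real-analytic diffeomorphism in dimension four \cite{Herman}, and for minimal \cite{Rees} and strictly ergodic \cite{BCL} homeomorphisms of tori. Recently Lin and Tian \cite{LT} showed that a $C^\infty$ diffeomorphism in dimension at least three need not have ergodic measures of intermediate entropies.

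The answer may change when the entropy has a structural cause. One such cause is a specification-like property. Sun \cite{Sun} proved that a system with the approximate product property is uniquely ergodic exactly when its entropy vanishes, and such a system also has zero entropy if it is minimal. Another cause is topology. By a theorem of Manning \cite{Manning}, a continuous map $f$ of a closed manifold $M$ satisfies
\begin{equation}\label{manning}
h(f)\ge\log|\lambda|\quad\text{for every eigenvalue $\lambda$ of $f_*$ on }H_1(M;\CC).
\end{equation}
In the examples on manifolds mentioned above, the entropy can be removed by a homotopy. When it cannot, one expects some form of global shadowing to produce many closed invariant sets, as it does for maps homotopic to an Anosov automorphism \cite{Franks}. This leads to a question usually attributed to Herman: \emph{must all eigenvalues of a minimal diffeomorphism on the first homology group have modulus one?} For tori of low dimension the answer is positive.

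\begin{theorem}[dos Santos and Urz\'ua-Luz \cite{SU}]\label{thmsu}
If $n\le4$, then every eigenvalue of the linear part of a minimal homeomorphism of $\TT^n$ is a root of unity.
\end{theorem}

The case $n\ge5$ was left open in \cite{SU}. We know of no earlier example of a minimal homeomorphism of a closed manifold with an eigenvalue off the unit circle.

We show that the answer is negative in every finite class of differentiability, and we identify the only obstruction. Say that $L\in\GL(n,\ZZ)$ has a \emph{hyperbolic factor} if some irreducible factor over $\QQ$ of its characteristic polynomial has no root of modulus one. Let $m(L)$ be the number of distinct irreducible factors.

\begin{theorem}\label{thmmain}
Let $L\in\GL(n,\ZZ)$, let $k\ge m(L)+4$ and let $r$ be a positive integer. Then $L\oplus I_k$ is the linear part of a minimal volume-preserving $C^r$ diffeomorphism of $\TT^{n+k}$ if and only if $L$ has no hyperbolic factor.
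\end{theorem}

A matrix without hyperbolic factor may well have eigenvalues of modulus greater than one. A Salem number of degree four gives a minimal $C^r$ diffeomorphism of $\TT^9$ whose entropy no homotopy can remove (Example \ref{exsalem}). Since the obstruction is valid on every manifold, we obtain the full list of possible eigenvalues.

\begin{corollary}\label{coreig}
Let $r$ be a positive integer and let $\lambda\in\CC$. The following are equivalent:
\begin{enumerate}
\item $\lambda$ is an eigenvalue on $H_1(M;\CC)$ of a minimal homeomorphism of some closed connected manifold $M$.
\item $\lambda$ is an eigenvalue of the linear part of a minimal volume-preserving $C^r$ diffeomorphism of some torus.
\item $\lambda$ is an algebraic integer with a Galois conjugate of modulus one.
\end{enumerate}
\end{corollary}

Let us describe the main difficulty. If $L$ has no hyperbolic factor, then its center direction is dense in $\TT^n$, and one would like to push every orbit slowly along this direction into a given small ball. A push fixed in advance cannot work, because the expansion of $L$ always leaves points that avoid the moving ball. The push has to depend on where the orbit is going to be when the push ends. If this takes $T$ steps, then the required information is a function whose $C^r$ norm is exponentially large in $T$.

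We multiply this function by a still smaller exponential and record the result in an auxiliary coordinate. A saddle much stronger than $L$ magnifies the record before the $T$ steps are over, and the magnified record determines the push. Afterwards the push, the magnification and the record are all undone. The perturbed map is therefore smoothly conjugate to a product, and the operation can be repeated for the next ball.

For homeomorphisms no auxiliary coordinates are needed, and we can control all invariant measures. This settles the problem of \cite{SU} in every dimension.

\begin{theorem}\label{thmhomeo}
Let $L\in\GL(n,\ZZ)$. The following are equivalent:
\begin{enumerate}
\item $L$ is the linear part of a minimal homeomorphism of $\TT^n$.
\item $L$ is the linear part of a strictly ergodic homeomorphism of $\TT^n$.
\item $L$ has the eigenvalue $1$ and has no hyperbolic factor.
\end{enumerate}
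\end{theorem}

In particular, the bound $n\le4$ in Theorem \ref{thmsu} is sharp, and strict ergodicity is compatible with entropy that is forced by homology.

Our proofs use approximation by conjugation \cite{AK}, in the Baire category form of Fathi and Herman \cite{FH}. Magnifying a tiny oscillating perturbation by a saddle is a familiar device in finite smoothness \cite{Mis,Yomdin}. Undoing a computation after its result has been used is an idea from reversible computing \cite{Bennett}. The use of towers in Section \ref{sechomeo} follows Glasner and Weiss \cite{GW}, while our fiber maps may have positive entropy. The obstruction given by a hyperbolic factor is not new: it follows from the work of Franks \cite{Franks} and Ma\~n\'e \cite{Mane}.

Two questions are not settled here. The expansion rate of our saddle grows linearly with $r$, so the construction does not give a $C^\infty$ example. We also do not know whether the diffeomorphisms in Theorem \ref{thmmain} can be uniquely ergodic.

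\section{Definitions and Basic Properties}

Let $\TT=\RR/\ZZ$. Tori carry their flat metrics $d$, and volume means Lebesgue measure. The \emph{linear part} of a homeomorphism of $\TT^n$ is its action on $H_1(\TT^n;\ZZ)=\ZZ^n$. Uniformly close homeomorphisms have the same linear part. A homeomorphism of a compact metric space is \emph{minimal} if every forward orbit is dense. It is \emph{strictly ergodic} if it is minimal and has only one invariant probability measure. Equivalently, it has only one invariant probability measure and this measure has full support.

Let $L\in\GL(n,\ZZ)$ have no hyperbolic factor and let $m\ge m(L)$. Choose eigenvalues $\zeta_1,\dots,\zeta_m$ of modulus one, with repetitions allowed, that include a root of every irreducible factor. Write $\zeta_j=e^{2\pi i\gamma_j}$ and $\gamma=(\gamma_1,\dots,\gamma_m)\in\TT^m$. Let $E_j\subset\CC^n$ be the generalized eigenspace of $\zeta_j$, and let $E\subset\RR^n$ consist of the real parts of the vectors in $E_1+\dots+E_m$.

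\begin{lemma}\label{lemdense}
There is $c\in E$ such that $\langle k,c\rangle\ne0$ for every nonzero $k\in\ZZ^n$. Hence the line $\RR c$ is dense in $\TT^n$.
\end{lemma}

\begin{proof}
The rational vectors that annihilate $E$ form a subspace $V\subset\QQ^n$ which is invariant under the transpose $L^{\top}$ and annihilates every $E_j$. Suppose that $V\neq0$. The characteristic polynomial of $L^\top|_V$ has rational coefficients, so some $\zeta_j$ is one of its roots. A corresponding eigenvector in $V\otimes\CC$ annihilates the generalized eigenspaces of all other eigenvalues of $L$. As it also annihilates $E_j$, it is zero, which is absurd. So each nonzero $k\in\ZZ^n$ vanishes only on a proper subspace of $E$, and we choose $c$ outside these countably many subspaces.
\end{proof}

The next lemma says that any displacement in $E$ can be built up, and removed again, by small translations.

\begin{lemma}\label{lemslow}
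Let $c\in E$ and let $P\subset\RR$ be a compact interval. For $\delta>0$ let $(\varphi_\delta,\theta_\delta)\in\TT^m\times\RR$ be given, where $\theta_\delta$ tends to the midpoint of $P$ as $\delta\to0$. Then for small $\delta$ there are smooth maps $D_\delta:\TT^m\times\RR\to\RR^n$ which vanish for $\theta$ outside the middle half of $P$, such that $D_\delta(\varphi_\delta,\theta_\delta)=c$ and
$$D_\delta(\varphi+\gamma,\theta+\delta)-LD_\delta(\varphi,\theta)\longrightarrow0
\quad\text{in $C^\infty$ as }\delta\to0.$$
\end{lemma}

\begin{proof}
By adding solutions and taking real parts, it suffices to find a $\CC^n$-valued solution for $c\in E_j$. Put $B=\zeta_j^{-1}L-I$ and choose $J\ge1$ with $B^Jc=0$. Let $\psi$ be a smooth function supported in the middle third of $P$ and equal to $1$ near the midpoint. With the notation $\Delta h(\theta)=h(\theta+\delta)-h(\theta)$, set
$$h(\theta)=\psi(\theta)\binom{(\theta-\theta_\delta)/\delta}{J-1}
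\quad\text{and}\quad
u=\sum_{a=0}^{J-1}(\Delta^{J-1-a}h)\,B^ac.$$
For small $\delta$ we have $\Delta^{J-1}h(\theta_\delta)=1$, and the differences of lower order vanish at $\theta_\delta$. So $u(\theta_\delta)=c$. By telescoping, $\Delta u-Bu=(\Delta^Jh)c$. The functions $\delta^{J-1}h$ are bounded in every $C^s$ norm, hence $\Delta^Jh=O(\delta)$ in every $C^s$ norm. Put $e(\varphi)=\exp(2\pi i(\varphi-\varphi_\delta)_j)$ and $D_\delta(\varphi,\theta)=e(\varphi)u(\theta)$. Then
\[
D_\delta(\varphi+\gamma,\theta+\delta)-LD_\delta(\varphi,\theta)=\zeta_j\,e(\varphi)\,(\Delta u-Bu)(\theta)\longrightarrow0.\qedhere
\]
\end{proof}

We shall need to make choices that do not depend continuously on the point. The standard covering of $\TT^n$ by $n+1$ families of disjoint cubes allows us to make them smoothly, provided that we try $n+1$ times.

\begin{lemma}\label{lemcubes}
Let $a_0,\dots,a_n:\TT^n\to[0,1]$ be arbitrary functions and let $0<\ep<1$. There are smooth functions $u_0,\dots,u_n:\TT^n\to[0,1]$ with the following properties.
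\begin{enumerate}
\item $\|u_j\|_{C^r}\le B_{n,r}\,\ep^{-r}$, where $B_{n,r}$ depends only on $n$ and $r$.
\item For every $x\in\TT^n$ there are $j$ and $x'$ with $d(x,x')\le\ep$ and $u_j(x)=a_j(x')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take an integer $\nu$ between $\sqrt n/\ep$ and $2\sqrt n/\ep$. The $j$-th grid is the standard division of $\TT^n$ into cubes of side $1/\nu$, translated by $\frac{j}{(n+1)\nu}(1,\dots,1)$. The core of a cube consists of its points at distance at least $\frac1{2(n+1)\nu}$ from its boundary. Each of the $n$ coordinates of a point is closer than this to the walls of at most one grid. So every point lies in a core of one of the $n+1$ grids. On a cube of the $j$-th grid with center $x'$, let $u_j$ be $a_j(x')$ times a rescaled copy of a fixed bump function, which equals $1$ on the core and vanishes near the boundary.
\end{proof}

\section{Proof of Theorem \ref{thmmain}}

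\subsection{Sufficiency}

Suppose that $L$ has no hyperbolic factor. Put $m=k-4$ and take $\gamma$ and $E$ as above. We write
$$\TT^{n+k}=\TT^n\times Q,\qquad Q=\TT^m\times\TT\times\TT^2\times\TT,$$
with coordinates $x\in\TT^n$ and $(\varphi,w,y,\theta)\in Q$. The coordinate $y$ will hold the record, $w$ will set the speed of the saddle, and $\theta$ will be a clock.

Fix a smooth function $b:\TT\to\RR$ such that
$$b(w+\tfrac12)=-b(w),\quad b=0\text{ on }[-\tfrac18,\tfrac18],\quad b\ge0\text{ on }[0,\tfrac12],\quad b(\tfrac14)=1.$$
Fix a smooth function $\xi:\TT\to[0,1]$ supported in $(-\frac18,\frac18)$ and equal to $1$ near $0$. Let $Z^s$ be the Hamiltonian flow of a smooth function on $\TT^2$ that equals $y_1y_2$ near $[-\frac14,\frac14]^2$, so that
\begin{equation}\label{saddle}
Z^s(y_1,0)=(e^sy_1,0)\quad\text{if $s\ge0$ and }e^s|y_1|\le\tfrac14.
\end{equation}
Put $\Lambda=\max\{\|L\|,\|L^{-1}\|\}$ and $C_0=8(n+1)r\log\Lambda$. A \emph{model} is a map
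$$f_{C,\al}(x,\varphi,w,y,\theta)=\big(Lx,\ \varphi+\gamma,\ w,\ Z^{Cb(w)}y,\ \theta+\al\big),
\qquad C>C_0,\ \al\in\TT.$$

We work in the group of volume-preserving $C^r$ diffeomorphisms with the $C^r$ topology, which is completely metrizable. Let $\cC$ be the set of all conjugates of models by volume-preserving $C^\infty$ diffeomorphisms. For an open set $O\subset\TT^{n+k}$, let $\cU(O)$ be the set of maps all of whose forward orbits meet $O$. By compactness, $\cU(O)$ is open.

\begin{definition}
An open set $O$ is a \emph{target} for $g$ if $g$ belongs to the closure of $\cC\cap\cU(O)$.
\end{definition}

We shall prove that every nonempty open set is a target for every model. Three rules will be used.
\begin{enumerate}
\item[(T1)] If $O$ is a target for $g$ and $H$ is a volume-preserving $C^\infty$ diffeomorphism, then $H(O)$ is a target for $HgH^{-1}$.
\item[(T2)] The maps for which $O$ is a target form a closed set.
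\item[(T3)] If $O'$ is a target for $g$ and $\overline{O'}\subset\bigcup_{t\ge0}g^{-t}(O)$, then $O$ is a target for $g$.
\end{enumerate}
The first two are immediate. The third holds because the inclusion persists for all maps near $g$. By (T2), it suffices to treat a model $f=f_{C,\al}$ with $\al=p/q$, written in lowest terms.

\begin{definition}
A \emph{schedule} consists of $\theta_0\in\RR$, an integer $N\ge1$, a number $\ell>0$ and a smooth $\frac1q$-periodic map $\kappa:\RR\to\TT$ such that
$$(2N+1)\ell<\tfrac1q,\qquad C':=(1-2N\ell q)\,C>C_0,$$
and
\begin{enumerate}
\item $\kappa=0$ on $[\theta_0+2N\ell,\ \theta_0+\frac1q]$;
\item $\kappa(\theta+\ell)=\kappa(\theta)+\frac12$ for $\theta_0\le\theta\le\theta_0+(2N-1)\ell$;
\item $\kappa=\frac i2$ on $P_i:=[\theta_0+i\ell-\frac\ell8,\ \theta_0+i\ell+\frac\ell8]$ for $0\le i\le 2N$.
\end{enumerate}
\end{definition}

Given $\theta_0$ and $N$, every small $\ell$ is allowed, and $\kappa$ can be any smooth path from $0$ to $\frac12$ between $P_0$ and $P_1$ that joins the constant pieces smoothly. For a schedule and $\delta>0$, define
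$$\sigma(w,\theta)=\frac1\delta\int_{\theta_0}^{\theta}\big(Cb(w+\kappa(\tau))-C'b(w)\big)\,d\tau.$$
By (2) and the symmetry of $b$,
\begin{equation}\label{cancel}
\int_{\theta_0}^{\theta_0+2j\ell}b(w+\kappa(\tau))\,d\tau=0\quad\text{for }0\le j\le N.
\end{equation}
Together with (1) and the choice of $C'$, this shows that $\sigma$ is $\frac1q$-periodic in $\theta$. So
$$H_\delta(x,\varphi,w,y,\theta)=\big(x,\ \varphi,\ w+\kappa(\theta),\ Z^{\sigma(w,\theta)}y,\ \theta\big)$$
is a volume-preserving $C^\infty$ diffeomorphism. Denote
$$f_\delta=f_{C',\al+\delta}\quad\text{and}\quad g_\delta=H_\delta f_\delta H_\delta^{-1}.$$
Let $\cR$ be the set of points with $b(w)=0$ and $\theta\in P_0\cup P_2\cup\dots\cup P_{2N}$ modulo $\frac1q$.

\begin{lemma}\label{lemschedule}
For every schedule the following hold.
\begin{enumerate}
\item $g_\delta\to f$ in $C^\infty$ as $\delta\to0$.
\item The function $w-\kappa(\theta)$ is $g_\delta$-invariant. If $\kappa$ is constant on $[\theta,\theta+\delta]$, then $g_\delta$ does not change $w$. If moreover $b(w)=0$, then it does not change $y$.
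\item $H_\delta$ commutes with every diffeomorphism that is the identity outside $\cR$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $\kappa$ and $\sigma$ are $\frac1q$-periodic, a direct computation gives
$$g_\delta(x,\varphi,w,y,\theta)=\big(Lx,\ \varphi+\gamma,\ w+\kappa(\theta+\delta)-\kappa(\theta),\ Z^{s}y,\ \theta+\al+\delta\big),$$
where
$$s=C\int_0^1b\big(w+\kappa(\theta+t\delta)-\kappa(\theta)\big)\,dt.$$
This proves (1) and (2). On $\cR$ we have $\kappa=0$, and $\sigma=0$ by \eqref{cancel}. So $H_\delta$ is the identity on $\cR$, which proves (3).
\end{proof}

We first bring every orbit to prescribed values of the auxiliary coordinates. We shall use that, for every $\rho>0$, the set
$$\mathcal T_\rho=\{t\in q\ZZ:\ d(t\gamma,0)<\rho\}$$
has bounded gaps.

\begin{lemma}\label{lemA}
If an open set $V\subset Q$ contains a point with $w=0$, then $\TT^n\times V$ is a target for every model.
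\end{lemma}

\begin{proof}
Choose $\rho>0$, an interval $\Theta$ and $z_*\in\TT^m\times\TT^2$ such that $\xi=1$ on $(-\rho,\rho)$ and $V$ contains all points with
$$|w|<\rho,\qquad\theta\in\Theta,\qquad d\big((\varphi,y),z_*\big)\le3\rho.$$
Take a schedule with $N=1$ and $[\theta_0,\theta_0+\ell]\subset\Theta$. Let $\kappa$ have constant values $\kappa_i$ on finitely many disjoint intervals $J_i$ between $P_0$ and $P_1$, chosen so that every point of $\TT$ is at distance less than $\rho$ from some $-\kappa_i$. Take a smooth $\frac1q$-periodic map $\Gamma:\RR\to\RR^m\times\RR^2$ such that each $\Gamma(J_i)$ is $\rho$-dense in $\TT^m\times\TT^2$.

Let $K$ add $\xi(w)\Gamma(\theta)$ to $(\varphi,y)$ and fix the other coordinates. It preserves volume, and it commutes with $f$ since $b=0$ on the support of $\xi$. Hence $Kg_\delta K^{-1}\to f$. It remains to show that $Kg_\delta K^{-1}\in\cU(\TT^n\times V)$ for small $\delta$.

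Consider a forward orbit of $g_\delta$. Let $w_0$ be the constant value of $w-\kappa(\theta)$ on it, and choose $i$ with $|w_0+\kappa_i|<\rho$. There is a block of consecutive times during which $\theta$, taken modulo $\frac1q$, crosses $J_i$ in steps of length $\delta$. During this block $w=w_0+\kappa_i$ and $y$ is constant, by Lemma \ref{lemschedule}(2). At one of its first $q$ times, say $t_0$, we have $\theta\in J_i$ modulo $1$. At all times of the block that belong to $t_0+\mathcal T_\rho$ we again have $\theta\in J_i$, and $\varphi$ is within $\rho$ of its value at time $t_0$. If $\delta$ is small, independently of the orbit, the values of $\Gamma(\theta)$ at these times are $2\rho$-dense. So at one of these times the image of the orbit under $K$ lies in $\TT^n\times V$.
\end{proof}

The following lemma is the main step.

\begin{lemma}\label{lemB}
If an open set $O$ contains a point with $w=\frac12$ and $y=0$, then $O$ is a target for every model.
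\end{lemma}

\begin{proof}
Let $(x_*,\varphi_*,\frac12,0,\theta_0)\in O$. Choose $\rho\in(0,\frac14)$ such that $O$ contains every point whose five components are at distance at most $\rho$ from those of this point. By Lemma \ref{lemdense}, there is $c\in E$ such that the segment $\{ac:0\le a\le1\}$ is $\frac\rho2$-dense in $\TT^n$.

Take a schedule with this $\theta_0$, with $N=n+1$ and with $(2N+1)\ell<\rho$. Between $P_0$ and $P_1$, let $\kappa$ take values in $[0,\frac12]$ and equal $\frac14$ on an interval of length $\frac\ell2$. For odd $i$ and $\theta\in P_i$ we then have
\begin{equation}\label{gain}
\sigma(0,\theta)=S:=\frac C\delta\int_{\theta_0}^{\theta_0+\ell}b(\kappa(\tau))\,d\tau\ \ge\ \frac{C\ell}{2\delta}.
\end{equation}
From now on only $\delta$ varies, and all implied constants are independent of $\delta$. Choose times $t_0=0<t_1<\dots<t_{2N}$ in $\mathcal T_\rho$ with $t_i=i\ell/\delta+O(1)$, and put $T=t_{2N}$.

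For $0\le j\le n$ and $x'\in\TT^n$, choose $a_j(x')\in[0,1]$ such that $L^{t_{2j+1}}x'+a_j(x')c$ is at distance at most $\frac\rho2$ from $x_*$. Apply Lemma \ref{lemcubes} with $\ep=\frac\rho2\Lambda^{-T}$. We get smooth functions $u_j:\TT^n\to[0,1]$ with $\|u_j\|_{C^r}=O(\Lambda^{rT})$ such that for every $x\in\TT^n$,
\begin{equation}\label{hit}
d\big(L^{t_{2j+1}}x+u_j(x)c,\ x_*\big)\le\rho\quad\text{for some }j\in\{0,\dots,n\}.
\end{equation}

\smallskip\noindent\textbf{Step 1. The record.}
For $0\le t\le T+1$, let $I_t\subset\TT$ be the open interval of length $\delta$ centered at $\theta_0+t(\al+\delta)$. Modulo $\frac1q$ its center is $\theta_0+t\delta$, so these intervals are disjoint. Fix a smooth function $\chi$ supported in $(-\frac12,\frac12)$ with $\chi(0)=1$. For $\theta\in I_t$ with $t_{2j}<t\le t_{2j+2}$, define
$$G(x,w,\theta)=\rho\,e^{-S}\,u_j(L^{-t}x)\,\xi(w)\,\chi\Big(\frac{\theta-\theta_0-t(\al+\delta)}{\delta}\Big).$$
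Put $G=0$ for all other $\theta$. Let $K_1$ add $(G,0)$ to $y$ and fix the other coordinates.

The map $f_\delta$ preserves $w$, and it does not change $y$ if $\xi(w)\ne0$. Therefore
$$K_1f_\delta K_1^{-1}=R_1f_\delta,$$
where $R_1$ adds $(G-G\circ f_\delta^{-1},0)$ to $y$. By the definition of $G$, this difference vanishes unless $\xi(w)\neq0$ and $\theta\in I_{t_{2j}+1}$ for some $0\le j\le N$. For small $\delta$ this interval lies in $P_{2j}$ modulo $\frac1q$. So $R_1$ is the identity outside $\cR$. By \eqref{gain} and $T=2(n+1)\ell/\delta+O(1)$, we have
\begin{equation}\label{small}
\|G-G\circ f_\delta^{-1}\|_{C^r}=O\big(e^{-S}\Lambda^{2rT}\delta^{-r}\big)
=O\Big(\delta^{-r}\exp\Big(-\frac{(C-C_0)\ell}{2\delta}\Big)\Big).
\end{equation}
Thus $R_1\to\id$ in $C^r$.

\smallskip\noindent\textbf{Step 2. The push.}
Apply Lemma \ref{lemslow} to each $P_{2j+1}$, add the resulting maps and extend the sum $\frac1q$-periodically in $\theta$. We obtain a smooth map $D:\TT^m\times\TT\to\RR^n$, supported modulo $\frac1q$ over the middle halves of the intervals $P_{2j+1}$, such that
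\begin{equation}\label{Dvalue}
D(\varphi_*+t_{2j+1}\gamma,\ \theta_0+t_{2j+1}\delta)=c\quad\text{for }0\le j\le n,
\end{equation}
and such that
$$D^*(\varphi,\theta):=D(\varphi,\theta)-LD(\varphi-\gamma,\theta-\delta)\longrightarrow0\quad\text{in }C^\infty.$$
Fix a smooth function $\eta:\TT^2\to\RR$ with $\eta(y_1,0)=y_1/\rho$ for $0\le y_1\le\rho$. Let $K_2$ add $\xi(w-\frac12)\eta(y)D(\varphi,\theta)$ to $x$ and fix the other coordinates.

If this translation is nonzero at a point or at its image under $g_\delta$, then $g_\delta$ does not change $w$ and $y$ at that point, by Lemma \ref{lemschedule}(2). Therefore
$$K_2g_\delta K_2^{-1}=R_2g_\delta,$$
where $R_2$ adds $\xi(w-\frac12)\eta(y)D^*(\varphi,\theta)$ to $x$. Thus $R_2\to\id$ in $C^\infty$.

\smallskip\noindent\textbf{Step 3. The perturbed map.}
The map $H=K_2H_\delta K_1$ is a volume-preserving $C^\infty$ diffeomorphism. By Lemma \ref{lemschedule}(3), $R_1$ commutes with $H_\delta$. It also commutes with $K_2$, since both maps preserve $\theta$ and are supported over disjoint sets of values of $\theta$. Hence
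\begin{equation}\label{converge}
Hf_\delta H^{-1}=R_1R_2\,g_\delta\longrightarrow f\quad\text{in }C^r.
\end{equation}

Let $q_*=(\varphi_*,0,0,\theta_0)\in Q$ and $x\in\TT^n$. Take $j$ as in \eqref{hit} and put $t=t_{2j+1}$. As $q$ divides $t$,
$$f_\delta^{\,t}(x,q_*)=(L^tx,\ \varphi_*+t\gamma,\ 0,\ 0,\ \theta_0+t\delta).$$
At this point $K_1$ changes $y$ to $(\rho e^{-S}u_j(x),0)$. By \eqref{gain} and \eqref{saddle}, $H_\delta$ then changes $y$ to $(\rho u_j(x),0)$, and it changes $w$ to $\frac12$. By \eqref{Dvalue}, $K_2$ then adds $u_j(x)c$ to the first component. So
$$Hf_\delta^{\,t}(x,q_*)=\big(L^tx+u_j(x)c,\ \varphi_*+t\gamma,\ \tfrac12,\ (\rho u_j(x),0),\ \theta_0+t\delta\big)\in O.$$

We have shown that the open set $\bigcup_{t\ge0}f_\delta^{-t}(H^{-1}O)$ contains $\TT^n\times\{q_*\}$. By compactness it contains $\TT^n\times\overline V$ for some open neighborhood $V$ of $q_*$. By Lemma \ref{lemA} and (T3), $H^{-1}O$ is a target for the model $f_\delta$. By (T1), \eqref{converge} and (T2), $O$ is a target for $f$.
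\end{proof}

\begin{lemma}\label{lemC}
Every nonempty open set $O$ is a target for every model.
\end{lemma}

\begin{proof}
Let $(x_*,\varphi_*,w_*,y_*,\theta_*)\in O$. Take a schedule with $N=1$, $\theta_0=\theta_*-\frac\ell2$ and $\kappa(\theta_*)=w_*-\frac12$. Let $y_\delta\in[0,1)^2$ be a lift of $Z^{-\sigma(1/2,\theta_*)}y_*$. Take a smooth $\frac1q$-periodic function $\beta$ that equals $1$ on $[\theta_0,\theta_0+2\ell]$ and vanishes, modulo $\frac1q$, outside the $\frac\ell{16}$-neighborhood of this interval.

Let $K$ add $\xi(w-\frac12)\beta(\theta)y_\delta$ to $y$. Then $Kf_\delta K^{-1}=Rf_\delta$, where $R$ adds
$$\xi(w-\tfrac12)\big(\beta(\theta)-\beta(\theta-\delta)\big)y_\delta$$
to $y$. For small $\delta$ the map $R$ is the identity outside $\cR$, and $R\to\id$ in $C^\infty$. So $H=H_\delta K$ satisfies $Hf_\delta H^{-1}=Rg_\delta\to f$. Moreover,
$$H(x_*,\varphi_*,\tfrac12,0,\theta_*)=(x_*,\varphi_*,w_*,y_*,\theta_*).$$
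By Lemma \ref{lemB}, $H^{-1}O$ is a target for $f_\delta$. We conclude by (T1) and (T2).
\end{proof}

By Lemma \ref{lemC} and (T1), the open set $\cU(O)\cap\overline\cC$ is dense in $\overline\cC$ for every nonempty open set $O$. Let $O$ run through a countable base. By Baire's theorem, minimal diffeomorphisms are dense in $\overline\cC$. Those that are close to a model have the linear part $L\oplus I_k$. This proves the `if' part of Theorem \ref{thmmain}.

\begin{remark}
For $r\ge2$ these diffeomorphisms have metric entropy at least $h(L)$ with respect to volume. Indeed, every element of $\cC$ has $(\TT^n,L)$ with Lebesgue measure as a factor. By Pesin's formula \cite{Pesin}, the metric entropy of a volume-preserving $C^2$ diffeomorphism $g$ equals $\inf_{t\ge1}\frac1t\int\log\|\bigwedge Dg^t\|$, where $\bigwedge$ denotes the action on the exterior algebra. So it is upper semicontinuous in $g$.
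\end{remark}

\subsection{Necessity}

The `only if' part of Theorem \ref{thmmain} is a special case of the next statement. We use the theorem of Ma\~n\'e \cite{Mane} that every minimal set of an expansive homeomorphism of a compact metric space is zero-dimensional.

\begin{proposition}\label{propobstruction}
Let $f$ be a minimal homeomorphism of a closed connected manifold $M$. Then its action on $H^1(M;\ZZ)$ has no hyperbolic factor.
\end{proposition}

\begin{proof}
Suppose that an irreducible factor $p$ of the characteristic polynomial has no root of modulus one. The kernel of $p(f^*)$ is an invariant subgroup of some rank $d\ge1$. Represent a basis of it by the components of a continuous map $h_0:M\to\TT^d$. Then $h_0$ is not null-homotopic, and $h_0\circ f$ is homotopic to $Ah_0$ for a hyperbolic matrix $A\in\GL(d,\ZZ)$. So $h_0\circ f-Ah_0$ lifts to a continuous map $u:M\to\RR^d$.

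As in \cite{Franks}, split $u=u^++u^-$ along the unstable and stable spaces of $A$ and put
$$v=\sum_{i\ge0}A^{-i-1}u^+\circ f^i-\sum_{i\ge1}A^{i-1}u^-\circ f^{-i}.$$
The series converge uniformly and $Av-v\circ f=u$. Hence $h=h_0+v$ satisfies $h\circ f=Ah$. Its image is a connected minimal set of the expansive homeomorphism $A$, so it is a point. This is impossible, because $h$ is homotopic to $h_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coreig}]
Clearly (2) implies (1), and (1) implies (3) by Proposition \ref{propobstruction}. Suppose that $\lambda$ is an algebraic integer with a conjugate $\zeta$ of modulus one. Then $\zeta^{-1}=\bar\zeta$ is an algebraic integer, so the companion matrix of the minimal polynomial of $\lambda$ is invertible over $\ZZ$. It has no hyperbolic factor, and Theorem \ref{thmmain} gives (2).
\end{proof}

\section{Examples}

\begin{example}\label{exsalem}
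Let $A$ be the companion matrix of the irreducible polynomial
$$t^4-t^3-t^2-t+1.$$
The roots satisfy $t+t^{-1}=\frac12(1\pm\sqrt{13})$. Two of them lie on the unit circle, and the others are $\lambda\approx1.722$ and $\lambda^{-1}$. By Theorem \ref{thmmain}, for every $d\ge9$ and every finite $r$ there is a minimal volume-preserving $C^r$ diffeomorphism of $\TT^d$ with linear part $A\oplus I_{d-4}$. By Theorem \ref{thmhomeo}, for every $d\ge5$ there is a strictly ergodic homeomorphism with this linear part. By \eqref{manning}, every map in these homotopy classes has entropy at least $\log\lambda$.
\end{example}

\begin{example}
The obstruction does not depend on the size of the eigenvalue. By Corollary \ref{coreig}, every power of the number $\lambda$ above is an eigenvalue of a minimal diffeomorphism. The smaller number $\frac12(1+\sqrt5)$ is not an eigenvalue on $H_1$ of any minimal homeomorphism of a closed connected manifold.
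\end{example}

\begin{example}
The automorphism $A$ of Example \ref{exsalem} is ergodic. By a theorem of Marcus \cite{Marcus}, its orbit segments of length $T$ can be traced with any fixed precision as soon as the gaps between them exceed a bound of order $o(T)$. Lengthening each gap by a bounded amount, we can trace orbit segments of an irrational rotation $R$ at the same time. So $A\times R$ has the approximate product property, and by \cite{Sun} its invariant measures form a Poulsen simplex. Proposition \ref{propskew} below shows that $A\times R$ is nevertheless a uniform limit of strictly ergodic homeomorphisms of entropy at least $\log\lambda$. By \cite{Sun} again, none of these has the approximate product property.
\end{example}

\section{Homeomorphisms and Unique Ergodicity}\label{sechomeo}

\subsection{Skew Products}

Let $g$ be a strictly ergodic homeomorphism of an infinite compact metric space $X$, with invariant measure $\nu$. Let $A\in\GL(d,\ZZ)$ have an irreducible characteristic polynomial with a root of modulus one. Let $a:X\to\TT^d$ be continuous, and consider
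$$F(z,x)=\big(g(z),\ Ax+a(z)\big),\qquad(z,x)\in X\times\TT^d.$$

\begin{proposition}\label{propskew}
The map $F$ is a uniform limit of strictly ergodic homeomorphisms.
\end{proposition}

The proof rests on the following lemma. Here a push along the center direction corrects the ergodic average of a whole orbit segment.

\begin{lemma}\label{lemaverage}
Let $\Phi$ be a continuous real function on $X\times\TT^d$ with $|\Phi|\le1$ and $\iint\Phi\,d\nu\,dx=0$. For every $\ep>0$ there is a homeomorphism $H$ such that $HFH^{-1}$ is uniformly $\ep$-close to $F$ and
$$\Big|\int\Phi\circ H\,d\mu\Big|<7\ep\quad\text{for every $F$-invariant probability measure }\mu.$$
\end{lemma}

\begin{proof}
Denote $S_\ell=\frac1\ell\sum_{t=0}^{\ell-1}\Phi\circ F^t$. Let $v$ be the vector given by Lemma \ref{lemdense} for $A$ and one root of modulus one. If $d=1$, take $v=1$. The sequence $A^tv$ is either periodic or distributed on an ellipse according to a nonatomic measure. In both cases it is bounded, and its limit distribution gives no mass to the hyperplane $k^\perp$ for any nonzero $k\in\ZZ^d$.

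\smallskip\noindent\textbf{Step 1. Good points on center segments.}
We claim that there is $R>0$ such that for all large $\ell$,
\begin{equation}\label{meansmall}
\Big|\frac1R\int_0^RS_\ell(z,x+sv)\,ds\Big|<\ep\quad\text{for all }(z,x).
\end{equation}
By uniform approximation we may assume that $\Phi$ is a finite sum of terms $\Phi_k(z)e^{2\pi i\langle k,x\rangle}$ with $\int\Phi_0\,d\nu=0$. The contribution of $k=0$ tends to zero uniformly, since $g$ is uniquely ergodic. The contribution of $k\ne0$ is at most
$$\|\Phi_k\|_\infty\cdot\frac1\ell\sum_{t=0}^{\ell-1}\min\Big\{1,\frac1{R\,|\langle k,A^tv\rangle|}\Big\}.$$
Its limit as $\ell\to\infty$ tends to zero as $R\to\infty$. This proves the claim. If $d=1$ we take $R=1$, for which the terms with $k\ne0$ vanish. By \eqref{meansmall}, every segment $\{(z,x+sv):0<s<R\}$ contains a point where $|S_\ell|<\ep$.

\smallskip\noindent\textbf{Step 2. Boxes.}
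We divide $\TT^d$ into finitely many boxes
$$\{x+sv:\ x\in D_i,\ 0\le s\le h_i\}$$
with embedded and disjoint interiors, where each $D_i$ is a convex polytope transverse to $v$ and $h_i\ge R$. For $d=1$, cut the circle at one point. For $d\ge2$, use the first returns of the minimal flow along $v$ to a small flat transversal cube. Let $R'=\max h_i$.

Choose positive integers $\tau$, $\ell$ and $J$ such that \eqref{meansmall} holds and
$$\frac{R'}{\tau}\sup_t|A^tv|<\ep,\qquad\frac{4\tau}\ell<\ep,\qquad\frac dJ<\ep.$$
Subdivide the $D_i$ so that, for every $z$, the function $S_\ell(z,\cdot)$ varies by less than $\ep$ on every translate of every $D_i$. This does not change $R'$. The union $\partial$ of the boundaries of the boxes consists of finitely many pieces of affine hyperplanes.

\smallskip\noindent\textbf{Step 3. Local corrections.}
Write $(z_j,x_j)=F^{j\ell}(z,x)$ for $0\le j<J$, and fix $z^*\in X$. There are $u_0,\dots,u_{J-1}\in\TT^d$ such that, for $z=z^*$ and every $x$, we have $x_j\in\partial+u_j$ for at most $d$ indices $j$. Indeed, $d+1$ such conditions give $d+1$ affine equations for a lift of $x$. They can be solved only if the lifts of the $u_j$ satisfy one of countably many nontrivial affine relations. By compactness, the same conclusion holds with $\partial$ replaced by an open neighborhood $\partial^+$, and for all $z$ near $z^*$.

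Fix $j$ and translate the boxes by $u_j$. By Steps 1 and 2, each box has an interior level $s=s_i$ on which $|S_\ell(g^{j\ell}z^*,\cdot)|<2\ep$. On this box put
$$c_j(x+sv)=\vartheta_i(x)\big(\psi_i(s)-s\big).$$
Here $\psi_i$ is an increasing homeomorphism of $[0,h_i]$, and $\vartheta_i$ is a continuous function on the base of the box, with values in $[0,1]$, that vanishes on the boundary of the base. We choose them so that $x\mapsto x+c_j(x)v$ moves the part of the box outside $\partial^++u_j$ into a small neighborhood of the level $s_i$.

Then $c_j$ is continuous on $\TT^d$, we have $|c_j|\le R'$, and $x\mapsto x+\sigma c_j(x)v$ is a homeomorphism for every $\sigma\in[0,1]$. For all $z$ in a neighborhood $U(z^*)$ of $z^*$ and all $x$,
\begin{equation}\label{goodwindows}
\big|S_\ell\big(z_j,\ x_j+c_j(x_j)v\big)\big|<3\ep\quad\text{for all but at most $d$ indices }j.
\end{equation}

\smallskip\noindent\textbf{Step 4. The conjugacy.}
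By Rokhlin's lemma and the regularity of $\nu$, there are finitely many compact sets $K_e\subset X$, each contained in some $U(z_e^*)$, such that the sets $g^tK_e$ with $0\le t<J\ell$ are all disjoint and have total measure greater than $1-2\ep$. Take continuous functions $\beta_e:X\to[0,1]$ that equal $1$ on $K_e$ and whose supports have the same disjointness property. Put
$$\sigma(t)=\min\{1,\ t/\tau,\ (\ell-t)/\tau\}\quad\text{for }0\le t\le\ell.$$
For $z$ in the support of $\beta_e$, $0\le j<J$ and $0\le t<\ell$, define
$$H\big(F^t(z_j,x_j)\big)=F^t\big(z_j,\ x_j+\beta_e(z)\sigma(t)c_j(x_j)v\big),$$
using the functions $c_j$ constructed for $z_e^*$. Let $H$ be the identity elsewhere. Then $H$ is a continuous bijection, hence a homeomorphism.

Since $\sigma(0)=\sigma(\ell)=0$ and $|\sigma(t+1)-\sigma(t)|\le1/\tau$, the maps $HF$ and $FH$ differ by less than $\ep$, and only in the second component. So $HFH^{-1}$ is $\ep$-close to $F$. For $z\in\bigcup_eK_e$ and every $x$, \eqref{goodwindows} yields
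$$\Big|\frac1{J\ell}\sum_{t=0}^{J\ell-1}\Phi\big(HF^t(z,x)\big)\Big|\le3\ep+\frac dJ+\frac{4\tau}\ell<5\ep.$$
Every $F$-invariant probability measure projects to $\nu$, so it gives mass less than $2\ep$ to the part of $X\times\TT^d$ that does not lie over the towers. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propskew}]
Let $\mathcal B$ be the closure of the set of conjugates of $F$ in the group of homeomorphisms of $X\times\TT^d$ with the uniform topology. It is a Baire space. For a continuous real function $\Phi$ and $G\in\mathcal B$, let $I(\Phi,G)$ be the compact interval formed by the integrals of $\Phi$ with respect to the $G$-invariant probability measures. It depends upper semicontinuously on $G$. Hence the conditions
$$|I(\Phi,G)|<\ep\qquad\text{and}\qquad I(\Phi,G)\subset(0,\infty)$$
define open subsets of $\mathcal B$.

Given a conjugate $H_0FH_0^{-1}$, put $\bar\Phi=\iint\Phi\circ H_0\,d\nu\,dx$ and apply Lemma \ref{lemaverage} to a multiple of $\Phi\circ H_0-\bar\Phi$. We find conjugates $G$ of $F$ arbitrarily close to $H_0FH_0^{-1}$ for which $I(\Phi,G)$ lies in an arbitrarily small neighborhood of $\bar\Phi$. So the first condition is dense. If $\Phi\ge0$ and $\Phi\ne0$, then $\bar\Phi>0$ because $\nu$ has full support, and the second condition is dense as well.

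Impose the first condition for a countable dense set of functions and all rational $\ep>0$. Impose the second for one nonzero nonnegative function supported in each member of a countable base. The resulting residual subset of $\mathcal B$ consists of uniquely ergodic homeomorphisms whose invariant measure has full support.
\end{proof}

\subsection{Tori}

We now prove Theorem \ref{thmhomeo}. It is trivial that (2) implies (1). If (1) holds, then there is no fixed point, so the Lefschetz number $\det(I-L)$ vanishes. Together with Proposition \ref{propobstruction}, this gives (3).

Assume (3). Choose a maximal chain of $L^\top$-invariant subspaces of $\QQ^n$ whose first nonzero member is a line of fixed vectors. A basis of $\ZZ^n$ adapted to this chain gives coordinates on $\TT^n$ in which $L$ is block lower triangular. The first diagonal block is $(1)$. Every diagonal block has an irreducible characteristic polynomial, which has a root of modulus one by (3).

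Let $L_i$ be the upper left corner of $L$ formed by the first $i$ blocks. An irrational rotation is strictly ergodic and has the linear part $L_1$. Suppose that $g$ is a strictly ergodic homeomorphism with linear part $L_i$, and write
$$L_{i+1}=\begin{pmatrix}L_i&0\\B&A\end{pmatrix}.$$
The map $F(z,x)=(g(z),Ax+Bz)$ has the linear part $L_{i+1}$. By Proposition \ref{propskew}, there is a strictly ergodic homeomorphism so close to $F$ that it has the same linear part. By induction we obtain (2). \qed

\end{document}
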